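\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,microtype}
\usepackage[dvipsnames]{xcolor}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks,linkcolor={blue!60!black},citecolor=black]{hyperref}
\newcommand{\defn}[1]{\textcolor{Maroon}{\emph{#1}}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\bn}{bn}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\load}{load}
\newcommand{\PP}{\mathcal{P}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title{\bf Tight Bounds on the Expansion of\\ Gap-Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wood proved that $r$-shallow minors of $k$-gap-planar graphs have density $O((k+1)(r+1))$. We determine the maximum density up to an absolute constant factor for all $k\geq1$ and $r\geq0$. It is $\Theta((r+1)\,k^{1-1/F_{2r+3}})$, where $F_n$ is the $n$-th Fibonacci number. The upper bound extends to surfaces. We also show that $k$-gap-planar graphs have strong $r$-colouring number $O(kr^2)$, where the dependence on $r$ is best possible. The method shows that every class with polynomial expansion has polynomial strong colouring numbers, which answers a question of Joret and Wood.
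\end{abstract}

\section{Introduction}

A recurring question about beyond planar graphs is how much of the structure of planar graphs survives when a drawing\footnote{Graphs are finite and simple. In a \defn{drawing}, vertices are distinct points, and edges are simple curves that meet vertices only at their ends. Edges have finitely many common interior points, each of which is a crossing of exactly two edges. Drawings are in the plane unless stated otherwise.} may have some crossings. The standard example is the class of \defn{$k$-planar} graphs, which can be drawn with at most $k$ crossings on each edge. This paper is about a larger class, due to Bae et al.~\cite{Gap}; see \cite{EG} for a closely related notion. A graph is \defn{$k$-gap-planar} if it has a drawing in which each crossing can be charged to one of its two edges, with no edge receiving more than $k$ charges.

We measure the sparsity of these graphs by their shallow minors \cite{Sparsity}. A graph $H$ is an \defn{$r$-shallow minor} of $G$ if $G$ has pairwise disjoint connected subgraphs of radius at most $r$, one for each vertex of $H$, such that the subgraphs of adjacent vertices are joined by an edge of $G$. The \defn{density} of $H$ is $|E(H)|/|V(H)|$, and \defn{$\nabla_r(G)$} denotes the largest density of an $r$-shallow minor of $G$. A class has \defn{polynomial} (or \defn{linear}) \defn{expansion} if $\nabla_r$ is bounded on it by a polynomial (or linear) function of $r$.

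Wood~\cite{Wood} proved that every $k$-gap-planar graph $G$ satisfies
\begin{equation}\label{eq:Wood}
\nabla_r(G)\leq 18(k+1)(r+1).
\end{equation}
For $k$-planar graphs, a bound of the same order follows from their layered treewidth \cite{DEW,DMW}. We know of no better bound for either class when $r\geq1$. Yet for $r=0$ the right answer is $\Theta(\sqrt k)$ \cite{PT,Gap}, and $r$-shallow \emph{topological} minors have density only $O(\sqrt{k(r+1)})$ \cite{Wood}.

The main contribution of this paper is the optimal form of \eqref{eq:Wood}. Let $F_1=F_2=1$ and $F_{n+2}=F_{n+1}+F_n$.

\begin{thm}\label{Upper}
For all integers $k\geq1$ and $r\geq0$, every $k$-gap-planar graph $G$ satisfies
$$\nabla_r(G)\leq 2^{15}\,(r+1)\,k^{1-1/F_{2r+3}}.$$
\end{thm}

\begin{thm}\label{Lower}
For all integers $k\geq1$ and $r\geq0$, some $k$-gap-planar graph $G$ satisfies
$$\nabla_r(G)\geq 2^{-16}\,(r+1)\,k^{1-1/F_{2r+3}}.$$
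\end{thm}

For $r=0,1,2,3,\dots$ the exponent of $k$ is $\frac12,\frac45,\frac{12}{13},\frac{33}{34},\dots$. So for each fixed $r$, Theorem~\ref{Upper} improves \eqref{eq:Wood} by a power of $k$. The two theorems also show that \eqref{eq:Wood} has the right order exactly when $F_{2r+3}=\Omega(\log k)$, which happens from a depth of order $\log\log k$ onwards. The same exponents are optimal for $k$-planar graphs.

One could try to strengthen linear expansion in a different direction. Given a total order $\preceq$ of $V(G)$, a vertex $w\preceq v$ is \defn{$r$-reachable} from $v$ if some $vw$-path of length at most $r$ has all its internal vertices after $v$. The \defn{strong $r$-colouring number $\col_r(G)$} is the least $t$ for which there is an order with at most $t$ vertices $r$-reachable from each vertex \cite{KY}. It is known that $\nabla_r(G)\leq\col_{4r+1}(G)$ (see \cite{ER,Siebertz}), and that $k$-planar graphs have $\col_r\leq O(kr)$ \cite{vdHW}. For $k$-gap-planar graphs, the bound in \cite{Wood} is $(2r)^{O(r)}(k+1)^{3r/2}$. We show that the true growth in $r$ is quadratic.

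\begin{thm}\label{Col}
For all integers $k\geq0$ and $r\geq1$, every $k$-gap-planar graph $G$ satisfies $\col_r(G)\leq 2^{27}(k+1)r^2$. There are $1$-gap-planar graphs with $\col_r(G)\geq\Omega(r^2)$.
\end{thm}

The key lemma for Theorem~\ref{Col} does not mention drawings, and it has the following consequence.

\begin{thm}\label{Poly}
A graph class has polynomial expansion if and only if $\col_r$ is bounded on it by a polynomial in $r$. More precisely, for each $p\geq0$ there is a constant $C_p$ such that if $a\geq1$ and $\nabla_r(G)\leq a(r+1)^p$ for all $r\geq0$, then $\col_r(G)\leq C_p\,a^2r^{2p+1}$ for all $r\geq1$.
\end{thm}

This answers a question of Joret and Wood, recorded by Esperet and Raymond~\cite{ER}. Bousquet et al.~\cite{Brambles} introduced shallow brambles as a route to this question, and we use their results.

Theorems~\ref{Upper} and~\ref{Lower} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. Section~\ref{sec:surfaces} extends Theorem~\ref{Upper} to surfaces, and Section~\ref{sec:col} proves Theorems~\ref{Col} and~\ref{Poly}. No attempt is made to optimise constants.

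\section{Background}

Let \defn{$\crn(H)$} be the crossing number of $H$. The first lemma is the familiar sampling proof of the Crossing Lemma (see \cite{AZ}), with one probability for each colour class.

\begin{lem}\label{Sampling}
Let $H$ be a bipartite graph with colour classes $A,B$ and $m$ edges. For all $p,q\in(0,1]$,
$$pq\,m\leq 2p|A|+2q|B|+p^2q^2\crn(H).$$
\end{lem}

\begin{proof}
In a drawing with $\crn(H)$ crossings, adjacent edges do not cross. So each crossing involves two vertices of $A$ and two of $B$. Independently keep each vertex of $A$ with probability $p$, and each vertex of $B$ with probability $q$. Say $n'$ vertices, $m'$ edges and $c'$ crossings remain. Deleting an edge from each crossing leaves a planar bipartite graph, so $m'\leq2n'+c'$. Now take expectations.
\end{proof}

The next definitions are needed only in Section~\ref{sec:col}. A \defn{depth-$\rho$ bramble} in $G$ is a family of vertex sets, each inducing a connected subgraph of radius at most $\rho$, any two of which intersect or are joined by an edge. Its \defn{order} is the least size of a vertex set meeting all its members. Let \defn{$\bn_\rho(G)$} be the maximum order of such a bramble, and let \defn{$\omega_\rho(G)$} be the largest $t$ such that $K_t$ is a $\rho$-shallow minor of $G$.

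\begin{thm}[\cite{Brambles}]\label{Bramble}
For every graph $G$ and integer $\rho\geq0$,
$$\bn_\rho(G)\leq\col_{4\rho+1}(G)\qquad\text{and}\qquad \bn_\rho(G)\leq(5\rho+1)\,\omega_{5\rho+1}(G)^2.$$
\end{thm}

\section{Shallow Minors}\label{sec:upper}

This section proves Theorem~\ref{Upper}. Throughout, $k\geq1$ and $G$ is a $k$-gap-planar graph, with a fixed drawing and a fixed charging of its crossings.

As in \cite{Wood}, we draw a shallow minor along paths of $G$. The difficulty, pointed out there, is that many paths can share one edge. Our approach is to keep track of how many do. If few do, then Lemma~\ref{Sampling} applies. If many do, then we find another dense minor with shorter paths.

A \defn{rooted model} of a graph $H$ in $G$ consists of pairwise disjoint rooted trees $T_v\subseteq G$ for $v\in V(H)$, and for each $vw\in E(H)$ an edge of $G$ between $T_v$ and $T_w$, called the \defn{link} of $vw$. The \defn{route} of $vw$ is the path between the roots of $T_v$ and $T_w$ that uses this link and otherwise lies in $T_v\cup T_w$. The \defn{length} of the model is the maximum length of a route. Every $r$-shallow minor of $G$ has a rooted model of length at most $2r+1$. For $f\in E(G)$, let \defn{$\load(f)$} be the number of routes containing $f$. Links have load 1, and in each tree the loads do not increase along a path leading away from the root.

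\begin{lem}\label{Drawing}
If an $m$-edge graph $H$ has a rooted model in $G$ of length at most $s$ with all loads at most $\ell$, then $\crn(H)\leq ks\ell m$.
\end{lem}

\begin{proof}
Place each vertex $v$ of $H$ at the root of $T_v$. Start each edge of $H$ as a curve along its link, and extend these curves through each tree from the leaves upwards, as follows. Let $x$ be a non-root vertex, and let $f$ be the edge to its parent. Exactly $\load(f)$ curves arrive at $x$ along the other edges. Bend them around $x$, keeping their order, and continue them side by side along $f$. This creates no crossings near $x$.

So the curves cross only near crossings of $G$. A crossing of $f$ and $f'$ that is charged to $f$ yields $\load(f)\load(f')\leq\ell\load(f)$ crossings. The total is at most $k\ell\sum_f\load(f)\leq k\ell sm$. Finally, remove any self-crossings by deleting loops.
\end{proof}

The next lemma handles large $r$. It also gives a direct proof of linear expansion, whereas the proof in \cite{Wood} passes through the larger class of gap-cover-planar graphs.

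\begin{lem}\label{Linear}
If a bipartite graph $H$ with $n$ vertices and $m$ edges has a rooted model in $G$ of length at most $s$, where $s\geq1$, then $m\leq256ksn$.
\end{lem}

\begin{proof}
Let $\ell:=2^{10}ks$. Repeat the following step while some load exceeds $\ell$. Choose an edge $xy$ of a tree $T_v$, with $x$ the parent of $y$, such that $\load(xy)>\ell$ and no edge of the subtree rooted at $y$ has load greater than $\ell$. Delete $xy$ from $T_v$, and let this subtree represent a new vertex in the colour class of $v$. The new vertex replaces $v$ as an end of every edge whose route used $xy$.

The graph stays simple and bipartite with $m$ edges, and no route length or load increases. Each new vertex has degree greater than $\ell$, and its tree is never cut again. So the final graph has at most $n+2m/\ell$ vertices, and by Lemma~\ref{Drawing} it has crossing number at most $ks\ell m$. Lemma~\ref{Sampling} with $p=q=16/\ell$ gives
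\begin{equation}\label{eq:linear}
p^2m\leq 2p\Big(n+\frac{2m}{\ell}\Big)+p^4ks\ell m=2pn+\tfrac12p^2m.
\end{equation}
Hence $m\leq4n/p=256ksn$.
\end{proof}

For real $a,b>0$ and an integer $s\geq0$, say $G$ \defn{supports} $(a,b,s)$ if some bipartite graph with $m\geq1$ edges, and with colour classes of sizes at most $m/a$ and $m/b$, has a rooted model in $G$ of length at most $s$. This property is symmetric in $a$ and $b$, and is preserved when $a$ or $b$ decreases. It never holds with $s=0$. The Fibonacci numbers come from the product $ab$ in the next lemma.

\begin{lem}\label{Split}
Suppose that $G$ supports $(a,b,s)$ with $a,b\geq16$, and let
$$1\leq\ell\leq\min\Big\{a,\ b,\ \frac{ab}{2^{11}ks}\Big\}.$$
Then $G$ supports $(\ell,\frac b3,s-1)$ or $(\frac a3,\ell,s-1)$.
\end{lem}

\begin{proof}
Take a bipartite graph $H$ with $m\geq1$ edges and colour classes $A,B$, where $|A|\leq m/a$ and $|B|\leq m/b$, together with a rooted model of length at most $s$. Call an edge of $H$ \defn{light} if every edge of its route has load at most $\ell$. Let $H_0$ be the spanning subgraph of $H$ formed by the $m_0$ light edges. By Lemma~\ref{Drawing}, $\crn(H_0)\leq ks\ell m_0\leq2^{-11}ab\,m_0$. Apply Lemma~\ref{Sampling} to $H_0$ with $p=16/b$ and $q=16/a$, and multiply by $ab$. This gives
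\begin{equation}\label{eq:light}
256m_0\leq64m+32m_0.
\end{equation}
So $m_0\leq m/3$.

The route of each of the other edges contains an edge of load greater than $\ell\geq1$. That edge is not a link, so it lies in a tree, and the edge of the route at the root of this tree also has load greater than $\ell$. By symmetry, we may assume that at least $m/3$ routes have such an edge at their root on the $A$-side.

Let $A'$ be the set of vertices $y$ such that $y$ is a child of the root $x$ of some $T_v$ with $v\in A$, and $\load(xy)>\ell$. Define a bipartite graph $H'$ with colour classes $A'$ and $B$ by joining such a vertex $y$ to $w\in B$ whenever $vw\in E(H)$ and its route uses $xy$. Represent $y$ by the subtree of $T_v$ rooted at $y$, and keep the trees $T_w$ and the links. This is a rooted model of $H'$ of length at most $s-1$.

The degree of $y$ in $H'$ is $\load(xy)$. So $m':=|E(H')|$ satisfies $m'\geq\ell|A'|$ and $m'\geq m/3$. The latter gives $|B|\leq3m'/b$. Thus $G$ supports $(\ell,\frac b3,s-1)$.
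\end{proof}

\begin{proof}[Proof of Theorem~\ref{Upper}]
Let $s:=2r+1$, $N:=3\cdot2^{11}ks$ and $y:=(N/48)^{1/F_{s+2}}$. For $0\leq j\leq s+1$, let $x_j:=Ny^{-F_{j+1}}$. Then
$$x_0=x_1\geq x_2\geq\dots\geq x_{s+1}=48\qquad\text{and}\qquad x_{j+2}=x_jx_{j+1}/N.$$
Consider an $r$-shallow minor of $G$ with $n$ vertices and density $d$. It has a spanning bipartite subgraph $H$ with $m\geq dn/2$ edges. It suffices to show that $d<2x_0$, since $y\geq k^{1/F_{2r+3}}$ and so
$$2x_0=2N/y\leq2^{15}(r+1)k^{1-1/F_{2r+3}}.$$

If $y<3$, then Lemma~\ref{Linear} gives $d\leq512ks<2x_0$. Now assume $y\geq3$, so that $x_{j+1}\leq x_j/3$ for $1\leq j\leq s$. Suppose that $d\geq2x_0$. Then $H$ shows that $G$ supports $(x_0,x_1,s)$. We claim that
$$G\text{ supports }(\tfrac13x_j,\ x_{j+1},\ s-j)\qquad\text{for }1\leq j\leq s.$$
For $j=1$, apply Lemma~\ref{Split} with $a=b=x_1$ and $\ell=x_2$. Assume the claim for some $j<s$. Let $a:=x_j/3$, $b:=x_{j+1}$ and $\ell:=x_{j+2}$. Then $48\leq\ell\leq b\leq a$ and $\ell=ab/(2^{11}ks)\leq ab/(2^{11}k(s-j))$. By Lemma~\ref{Split}, $G$ supports
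$$(x_{j+2},\ \tfrac13x_{j+1},\ s-j-1)\qquad\text{or}\qquad(\tfrac19x_j,\ x_{j+2},\ s-j-1).$$
Since $x_j/9\geq x_{j+1}/3$, either outcome gives the claim for $j+1$. The case $j=s$ is a contradiction, because every route has length at least 1.
\end{proof}

\section{Lower Bound}\label{sec:lower}

This section proves Theorem~\ref{Lower}. The minor is a complete bipartite graph. View its edges as the entries of a matrix, and cut the matrix recursively into blocks, alternately by columns and by rows. The trees of the model follow these cuts, much as in a butterfly network. Making each cut cost about $k$ edges per block gives the exponent. To gain the factor $r+1$, we let the first few cuts cost more, and spread their crossings over the remaining levels.

\begin{lem}\label{Construction}
For every real $\kappa\geq1$ and integer $r\geq0$, there is a $\lfloor28\kappa\rfloor$-gap-planar graph $G$ with $\nabla_r(G)\geq\frac1{32}(r+1)\kappa^{1-1/F_{2r+3}}$.
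\end{lem}

\begin{proof}
\emph{Parameters.} Let $F:=F_{2r+3}$ and $h:=\lfloor\log_4(r+1)\rfloor$. For $0\leq j\leq2r+2$, let
$$\beta_j:=\max\{1,2^{2h-j}\}\qquad\text{and}\qquad \xi_j:=\beta_j\,\kappa^{1-F_{j+1}/F},$$
and let $x_j$ be the largest power of 2 not exceeding $\xi_j$. Then $x_0\geq x_1\geq\dots\geq x_{2r+2}=1$. For $0\leq j\leq2r$, the Fibonacci recurrence gives
\begin{equation}\label{eq:mj}
m_j:=\frac{x_jx_{j+1}}{x_{j+2}}\leq\frac{2\xi_j\xi_{j+1}}{\xi_{j+2}}=\frac{2\kappa\beta_j\beta_{j+1}}{\beta_{j+2}}\leq4\kappa\beta_j.
\end{equation}
For $0\leq j\leq t$ and $2h\leq t\leq2r$, we have $\beta_{t+1}=1$ and $\beta_j\leq4\beta_{j+2}$, so
\begin{equation}\label{eq:band}
x_{t+1}\,\frac{x_j}{x_{j+2}}\leq\kappa^{1-F_{t+2}/F}\cdot8\kappa^{F_{j+2}/F}\leq8\kappa.
\end{equation}

\emph{The graph.} Let $W$ and $U$ be disjoint sets of sizes $x_0$ and $x_1$. For $0\leq j\leq2r+2$, let $\PP_j$ be a partition of $W$ (for even $j$) or of $U$ (for odd $j$) into parts of size $x_j$, chosen so that $\PP_{j+2}$ refines $\PP_j$. For $0\leq j\leq2r+1$, a \defn{$j$-cell} is a pair $(P,Q)\in\PP_j\times\PP_{j+1}$. If $j\leq2r$, its \defn{children} are the $x_j/x_{j+2}$ cells $(Q,P')$ with $P'\in\PP_{j+2}$ and $P'\subseteq P$. The cells thus form a tree with root $(W,U)$.

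The vertices of $G$ at \defn{level} $j$ are the pairs $(C,v)$, where $C=(P,Q)$ is a $j$-cell and $v\in Q$. The following edges have \defn{type} $j$ and \defn{belong} to the $j$-cell $C=(P,Q)$.
\begin{itemize}
\item If $j<2r$, join each vertex $(C,v)$ to each vertex $(C',v)$ such that $C'$ is a grandchild of $C$.
\item If $j=2r$, join $(C,u)$ to $((Q,\{w\}),w)$ for all $u\in Q$ and $w\in P$.
\end{itemize}
In both cases, exactly $m_j$ edges belong to $C$.

For $v\in U\cup W$, the vertices with second coordinate $v$ induce a tree $T_v$ of depth $r$, whose root is at level 0 or 1. For all $u\in U$ and $w\in W$, an edge of type $2r$ joins $T_u$ and $T_w$. So $K_{x_0,x_1}$ is an $r$-shallow minor of $G$. Since $\beta_1\geq4^h/2\geq(r+1)/8$, its density is at least
$$x_1/2\geq\xi_1/4\geq\tfrac1{32}(r+1)\kappa^{1-1/F}.$$

\emph{The drawing.} Give each cell $C$ an open interval $I_C$, so that the children of $C$ get disjoint subintervals of $I_C$. The \defn{slab} of $C$ is $I_C\times\mathbb R$. Place each vertex $(C,v)$ in the slab of $C$, with a generic first coordinate, and draw edges as straight segments. Each edge then lies in the slab of the cell to which it belongs. In particular, edges of the same type can cross only if they belong to the same cell. It remains to choose second coordinates.

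If $h=0$, give the vertices at level $j$ the second coordinate $(-1)^j(2r+2-j)$. Edges of different types lie in horizontal strips with disjoint interiors. By \eqref{eq:mj}, each edge is in at most $4\kappa$ crossings, and we are done.

Now assume $h\geq1$. Then $2(r-h)\geq2(4^h-1-h)\geq4^h$. Call an edge of type $j$ \defn{early} if $j<2h$, and \defn{late} if $2h\leq j<2r$. Even levels go above the horizontal axis and odd levels go below it. The \defn{height} of a point is its distance from this axis. Levels $2r$ and $2r+1$ get height 1, and all other levels will get heights greater than 1. So edges of type $2r$ cross only each other, at most $4\kappa$ times each. The two half-planes are treated separately. Fix $\sigma\in\{0,1\}$, let $t:=2h+\sigma$, and consider only levels and types with the parity of $\sigma$.

First we place the levels up to $t$. For each $Q\in\PP_{t+1}$, choose numbers
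$$y(Q,\sigma)>y(Q,\sigma+2)>\dots>y(Q,t)>1,$$
so that the intervals $[y(Q,t),y(Q,\sigma)]$ are pairwise disjoint. Put each vertex $(C,v)$ with $v\in Q$ and level $j\leq t$ at height $y(Q,j)$. Call the horizontal strip between heights $y(Q,j+2)$ and $y(Q,j)$ a \defn{band}. Bands have disjoint interiors, and each early edge lies in a band. The early edges in one band have the same type $j$, and at most $x_{t+1}x_j/x_{j+2}\leq8\kappa$ of them belong to any one cell, by \eqref{eq:band}. So each early edge crosses at most $8\kappa$ early edges.

Next, fix a $t$-cell $C=(P,Q)$. Let $E_C$ be the set of early edges in this half-plane that meet the slab of $C$. These edges belong to ancestors of $C$. So each band contains at most $8\kappa$ of them, and by \eqref{eq:mj},
$$|E_C|\leq\sum_{j=0}^{2h-1}4\kappa\beta_j<8\kappa\,4^h\leq16\kappa(r-h).$$
Scan the bands of height less than $y(Q,t)$ in order of decreasing height, and gather them into groups. Close a group as soon as it contains at least $16\kappa$ edges of $E_C$. This gives at most $r-h$ groups, each with at most $24\kappa$ edges of $E_C$. Cutting between the groups, and adding further cuts if necessary, we obtain heights
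$$y(Q,t)=z_0>z_1>\dots>z_{r-h}=1$$
such that at most $24\kappa$ edges of $E_C$ meet each open strip between consecutive heights. For $1\leq i\leq r-h$, put at height $z_i$ every vertex at level $t+2i$ whose cell is a descendant of $C$.

Each late edge now lies in the slab of one $t$-cell, between two consecutive heights chosen for that cell. So it crosses at most $24\kappa$ early edges. The only late edges it can cross have its own type and belong to its own cell, and there are at most $4\kappa$ of these. Charge each crossing between an early and a late edge to the late edge, and charge the other crossings arbitrarily. No edge receives more than $28\kappa$ charges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Lower}]
If $k\geq28$, apply Lemma~\ref{Construction} with $\kappa=k/28$. If $k<28$, it suffices to find a 1-gap-planar graph with $\nabla_r\geq(r+1)/1792$, because $28\cdot1792<2^{16}$. For $r<27$, a single edge will do. Otherwise, apply Lemma~\ref{Construction} with $\kappa=1$ and depth $r':=\lfloor(r+1)/28\rfloor-1$. Replace each edge by a path of 28 edges, each carrying at most one of its charges. The new graph is 1-gap-planar, and $r'$-shallow minors of the old graph are $(28r'+27)$-shallow minors of it. Since $28r'+27\leq r$, it has $\nabla_r\geq(r'+1)/32\geq(r+1)/1792$.
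\end{proof}

If we set $h:=0$ in the proof of Lemma~\ref{Construction}, whatever the value of $r$, then we obtain a $\lfloor4\kappa\rfloor$-planar graph with $\nabla_r\geq\frac14\kappa^{1-1/F_{2r+3}}$. So the exponent in Theorem~\ref{Upper} cannot be lowered even for $k$-planar graphs.

\section{Surface Extensions}\label{sec:surfaces}

A graph is \defn{$(g,k)$-gap-planar} if it has a drawing with the same charging property on a surface of Euler genus at most $g$. Wood~\cite{Wood} showed that such graphs have $\nabla_r\leq6(g+3152)(k+1)(r+1)$. The argument of Section~\ref{sec:upper} improves the dependence on both $k$ and $g$.

\begin{thm}\label{Surface}
For all integers $g,r\geq0$ and $k\geq1$, every $(g,k)$-gap-planar graph $G$ satisfies
$$\nabla_r(G)\leq2^{15}\sqrt{g+1}\,(r+1)\,k^{1-1/F_{2r+3}}.$$
\end{thm}

\begin{proof}
Read $\crn$ as the crossing number on the surface in which $G$ is drawn. The proof of Lemma~\ref{Drawing} is unchanged. By Euler's formula, a bipartite graph with $n'$ vertices embedded in this surface has at most $2n'+2g$ edges. So Lemma~\ref{Sampling} holds with $2g$ added to the right side. The same term is added in \eqref{eq:linear}, and the conclusion of Lemma~\ref{Linear} becomes
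\begin{equation}\label{eq:glinear}
m\leq256ksn+2^{14}gk^2s^2.
\end{equation}

Add the requirement $m\geq gab$ to the definition of `supports $(a,b,s)$'. The property remains symmetric and monotone, and Lemma~\ref{Split} still holds. Indeed, the right side of \eqref{eq:light} grows by $2gab\leq2m$, which still gives $m_0\leq m/3$. The graph $H'$ meets the new requirement since $m'\geq m/3\geq gab/3\geq g\ell b/3$.

Now use the notation of the proof of Theorem~\ref{Upper}, and suppose that $d\geq2\sqrt{g+1}\,x_0$. Since $dn/2\leq m\leq n^2/4$, we have $n\geq2d$, and so $m\geq d^2\geq gx_0^2$. Thus $G$ supports $(x_0,x_1,s)$. If $y\geq3$, the same induction gives a contradiction. If $y<3$, then $x_0>2^{11}ks$. By \eqref{eq:glinear}, either $m\leq512ksn$, in which case $d\leq2^{10}ks$, or $d^2\leq m\leq2^{15}gk^2s^2$. Both contradict $d\geq2\sqrt{g+1}\,x_0$.
\end{proof}

For fixed $k$ and $r$, the factor $\sqrt{g+1}$ is best possible, since a complete graph on $\Omega(\sqrt g)$ vertices embeds in a surface of Euler genus at most $g$ (see \cite{MT}).

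\section{Colouring}\label{sec:col}

We obtain vertex orders from separators that only need to destroy short paths. For an integer $\rho\geq1$, let \defn{$\sep_\rho(G)$} be the least integer $b$ with the following property. For every $Z\subseteq V(G)$ there is a set $X$ of at most $b$ vertices such that at most $|Z|^2/2$ ordered pairs $(y,z)\in Z\times Z$ are joined by a path of length at most $\rho$ in $G-X$. (A single vertex is a path of length 0.) This is a variant of the depth-$\rho$ linkedness of \cite{Brambles}.

Strong colouring numbers of geometric intersection graphs are often bounded by ordering the objects from large to small (see \cite{DPUY}). With no geometry available, we choose the sizes by minimising a potential.

\begin{lem}\label{Potential}
Let $a>0$ and $c\geq0$. If $\sep_\rho(G)\leq a\rho^c$ for every integer $\rho\geq1$, then $\col_r(G)\leq2^{3c+8}ar^c$ for every integer $r\geq1$.
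\end{lem}

\begin{proof}
We may assume that $G$ is non-empty. Fix $r$, and let $b:=a(2r)^c$, $\alpha:=2c+1$ and $\beta:=2c+2$. Consider a function $\lambda:V(G)\to\{0,1,2,\dots\}$. For integers $i,j\geq0$, define:
\begin{itemize}
\item $S_i:=\{v:\lambda(v)\geq i\}$;
\item $d_i(y,z)$ is the least length of a $yz$-path with no internal vertex in $S_{i+1}$, or $\infty$ if there is none;
\item $N_{i,j}:=\{(y,z)\in S_i\times S_i:d_i(y,z)\leq2^jr\}$.
\end{itemize}
Let
$$\Phi(\lambda):=\sum_{i,j\geq0}2^{i-\beta j}\,|N_{i,j}|.$$
This sum is finite. It is at least $2^{\lambda(v)}$ for every vertex $v$, since $(v,v)\in N_{\lambda(v),0}$. So only finitely many functions have potential below any given value, and we may choose $\lambda$ to minimise $\Phi$.

For $i,j\geq0$ and $v\notin S_{i+1}$, let $R_{i,j}(v):=\{z\in S_i:d_i(v,z)\leq2^jr\}$. Let $M$ be the maximum of $2^{-\alpha j}|R_{i,j}(v)|$ over all such $i,j,v$. The maximum exists because these sets have bounded size and are empty for large $i$. Order $V(G)$ by non-increasing $\lambda$. If $\lambda(v)=i$, then the vertices before $v$ are in $S_i$, and those after $v$ are not in $S_{i+1}$. So every vertex that is $r$-reachable from $v$ lies in $R_{i,0}(v)$, and $\col_r(G)\leq M$. It remains to bound $M$.

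Fix $i,j,v$ attaining the maximum, and let $Z:=R_{i,j}(v)$, so that $|Z|=2^{\alpha j}M$. Any two vertices of $Z$ can be joined through $v\notin S_{i+1}$, so $Z\times Z\subseteq N_{i,j+1}$. Let $X$ be the set given for $Z$ by the definition of $\sep_\rho(G)$ with $\rho=2^{j+1}r$. Then $|X|\leq2^{cj}b$. Define $\lambda'(x):=\max\{\lambda(x),i+1\}$ for $x\in X$, and let $\lambda'$ agree with $\lambda$ elsewhere. Primes denote the objects defined from $\lambda'$. Thus $S'_h=S_h\cup X$ for $h\leq i+1$, and $S'_h=S_h$ for $h>i+1$. In particular, $d'_h\geq d_h$ for all $h$.

First we count pairs that are lost. Since $X\subseteq S'_{i+1}$, any pair in $N'_{i,j+1}$ with neither entry in $X$ is joined by a path of length at most $2^{j+1}r$ in $G-X$. By the choice of $X$, at least $\frac12|Z|^2-2|X||Z|$ pairs lie in $N_{i,j+1}\setminus N'_{i,j+1}$. Their contribution to $\Phi(\lambda)$ is at least
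$$2^{i-\beta(j+1)}\big(\tfrac12|Z|^2-2|X||Z|\big)\geq2^{i+2cj-\beta}\big(\tfrac12M^2-2bM\big),$$
where we used $2\alpha-\beta=2c$ and $\alpha\leq\beta$.

Now we count pairs that are gained. Since $d'_h\geq d_h$, a pair in $N'_{h,t}\setminus N_{h,t}$ has an entry $x\in S'_h\setminus S_h$. So $h\leq i+1$ and $x\in X$. Also $x\notin S_{h+1}$, so $R_{h,t}(x)$ is defined and has size at most $2^{\alpha t}M$. The other entry lies in $X$ or in $R_{h,t}(x)$. Hence
$$|N'_{h,t}\setminus N_{h,t}|\leq2|X|\,2^{\alpha t}M+|X|^2.$$
As $\beta=\alpha+1$, the contribution of all gained pairs to $\Phi(\lambda')$ is at most
$$\sum_{h=0}^{i+1}2^h\big(4|X|M+2|X|^2\big)\leq2^{i+2cj}\big(16bM+8b^2\big).$$

Since $\Phi(\lambda')\geq\Phi(\lambda)$, we conclude that
$$\tfrac12M^2-2bM\leq2^\beta(16bM+8b^2).$$
If $M\geq b$, this gives $M\leq(4+48\cdot2^\beta)b$. So in every case $M\leq2^{2c+8}b=2^{3c+8}ar^c$.
\end{proof}

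\begin{proof}[Proof of Theorem~\ref{Poly}]
The `if' direction follows from the known inequality $\nabla_r(G)\leq\col_{4r+1}(G)$. For the rest, let $Z\subseteq V(G)$ and $\rho\geq1$. Consider the vertex sets that induce a connected subgraph of radius at most $\rho$ and contain more than half of $Z$. They pairwise intersect, so some set $X$ of at most $\bn_\rho(G)$ vertices meets them all. Every ball of radius $\rho$ in $G-X$ then contains at most half of $Z$. Thus $\sep_\rho(G)\leq\bn_\rho(G)$. By Theorem~\ref{Bramble}, and since $\omega_t(G)\leq2\nabla_t(G)+1$,
$$\sep_\rho(G)\leq(5\rho+1)\big(2a(5\rho+2)^p+1\big)^2\leq54\cdot49^p\,a^2\rho^{2p+1}.$$
Now apply Lemma~\ref{Potential}.
\end{proof}

We prove the upper bound in Theorem~\ref{Col} for the most general class considered in \cite{Wood}. A graph is \defn{$(g,k)$-gap-cover-planar} if it has a drawing on a surface of Euler genus at most $g$, and a set $C_e$ of at most $k$ vertices for each edge $e$, with the following property. Whenever two edges $e,f$ with no common end cross, $C_e$ contains an end of $f$ or $C_f$ contains an end of $e$. Every $(g,k)$-gap-planar graph qualifies: for each crossing charged to $e$, put one end of the other edge in $C_e$.

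Let $\delta_0:=3$, and let $\delta_g:=g+3152$ for $g\geq1$. If a graph is drawn on a surface of Euler genus at most $g$ so that only adjacent edges cross, then its density is at most $\delta_g$. For $g=0$ this follows from the Hanani--Tutte Theorem \cite{Tutte}, and for $g\geq1$ it is proved in \cite[Section~5]{Wood}. The next proof combines this fact with a congestion argument of the kind used for string graphs by Matou\v sek~\cite{Matousek}.

\begin{lem}\label{Separator}
For every $(g,k)$-gap-cover-planar graph $G$ and integer $\rho\geq1$,
$$\sep_\rho(G)\leq128\,\delta_g^2(k+1)(\rho+1)^2.$$
\end{lem}

\begin{proof}
Let $\delta:=\delta_g$ and $K:=(k+1)(\rho+1)$. Let $Z\subseteq V(G)$ and $n:=|Z|$. If $n\leq128\delta^2K(\rho+1)$, take $X:=Z$. Otherwise, let
$$L:=\Big\lfloor\frac{n^2}{512\delta^2K}\Big\rfloor\geq\frac{n^2}{1024\delta^2K}.$$
Choose a graph $H$ on $Z$, and for each $e\in E(H)$ a path $P_e$ in $G$ of length at most $\rho$ between the ends of $e$, so that each vertex of $G$ lies on at most $L$ of the paths. Do so with $m:=|E(H)|$ maximum.

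Say two edges of $H$ \defn{conflict} if their paths share a vertex or cross in the drawing. For $e\in E(H)$, let $D_e$ be the union of $V(P_e)$ and the sets $C_f$ with $f\in E(P_e)$. Then $|D_e|\leq K$. If $e$ and $e'$ conflict, then $P_{e'}$ meets $D_e$ or $P_e$ meets $D_{e'}$. So there are at most $mKL$ conflicting pairs.

Keep each vertex of $H$ independently with probability $p:=16\delta/n$. Then delete one edge from each surviving pair of conflicting edges that have no common end. Drawing each remaining edge $e$ close to $P_e$, we get a drawing in which only adjacent edges cross. Taking expectations, $p^2m-p^4mKL\leq\delta pn$. Since $p^2KL\leq\frac12$, this gives $m\leq2\delta n/p=n^2/8$.

Let $X$ be the set of vertices that lie on exactly $L$ of the paths. Then $|X|\leq(\rho+1)m/L\leq128\delta^2K(\rho+1)$. By the maximality of $m$, any two distinct vertices of $Z$ joined by a path of length at most $\rho$ in $G-X$ are adjacent in $H$. So at most $2m+n\leq n^2/2$ ordered pairs are joined by such a path.
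\end{proof}

Lemma~\ref{Potential} with $a=512\delta_g^2(k+1)$ and $c=2$ now gives the following.

\begin{thm}\label{ColCover}
For every $(g,k)$-gap-cover-planar graph $G$ and integer $r\geq1$,
$$\col_r(G)\leq2^{23}\delta_g^2(k+1)r^2.$$
\end{thm}

The acyclic chromatic number is at most $\col_2$ \cite{KY}, so it is $O((g+1)^2(k+1))$ for these graphs. The bounds in \cite{Wood} are $O((g+1)^6(k+1)^6)$ in general, and $O((k+1)^3)$ for $k$-gap-planar graphs.

\begin{proof}[Proof of Theorem~\ref{Col}]
The upper bound is the case $g=0$ of Theorem~\ref{ColCover}. For the lower bound, by Theorem~\ref{Bramble} it suffices to construct, for each $n\geq2$, a 1-gap-planar graph $G$ with $\bn_{18n}(G)\geq n^2/2$. (Micek and Ueckerdt~\cite{MU} use brambles in the same way for grids.)

Start from a plane $n\times n$ grid $\Gamma$, which serves only as a template. Around each vertex $v$ of $\Gamma$, draw $n$ small concentric circles, numbered $1,\dots,n$ from the inside. Near the middle of each edge $vw$ of $\Gamma$, draw a small plane $n\times n$ grid. Assign its rows to $v$ and its columns to $w$. For each $i$, add an edge from circle $i$ at $v$ to the first vertex of row $i$, and an edge from circle $i$ at $w$ to the first vertex of column $i$. Draw these \defn{spokes} side by side, leaving the circles radially, so that they cross only circles. At most four spokes start on circle $i$, and at most $4(i-1)$ cross it. So we can make circle $i$ into a cycle of length $4i$ in which each edge is crossed at most once. Charging each crossing to the cycle edge shows that the resulting graph $G$ is 1-gap-planar.

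Let $Q_{v,i}$ be the union of cycle $i$ at $v$, its spokes, and the rows and columns to which these spokes lead. Each vertex of $G$ lies in at most two of these subgraphs. Each vertex of $Q_{v,i}$ is within distance $n$ of its cycle. If $vw\in E(\Gamma)$, then $Q_{v,i}$ and $Q_{w,j}$ intersect for all $i,j$, and their cycles are joined in $Q_{v,i}\cup Q_{w,j}$ by a path of length $i+j$.

A \defn{thread} is a subgraph $Q_{v_1,i_1}\cup\dots\cup Q_{v_n,i_n}$, where $(v_1,\dots,v_n)$ is a row or column of $\Gamma$ and $i_1+\dots+i_n\leq2n$. Cycle $i$ has diameter $2i$. So from any vertex of its first cycle, the whole thread is within distance $4(i_1+\dots+i_n)+n\leq9n$. Every row thread meets every column thread, since each row of $\Gamma$ has a vertex adjacent to a vertex of each column. Hence the unions of one row thread and one column thread form a depth-$18n$ bramble.

Let $X\subseteq V(G)$ with $|X|<n^2/2$. Let $q_v$ be the number of indices $i$ such that $Q_{v,i}$ meets $X$. Then $\sum_vq_v\leq2|X|<n^2$, so the sum of $q_v$ over some row of $\Gamma$ is less than $n$. For each $v$ in this row, there is an index $i\leq q_v+1\leq n$ such that $Q_{v,i}$ avoids $X$. These choices give a row thread that avoids $X$. A column thread is found in the same way. So the bramble has order at least $n^2/2$.
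\end{proof}

\section{Open Problems}

Several questions remain.
\begin{itemize}
\item What is the maximum of $\nabla_r$ over $(g,k)$-gap-planar graphs when all three parameters vary? Theorem~\ref{Surface} is tight for fixed $g$, and for fixed $k$ and $r$, but we do not claim that it is tight in general.
\item What is the maximum of $\nabla_r$ over $k$-planar graphs, up to an absolute constant factor? Our drawings that gain the factor $r+1$ have edges with many crossings.
\item Do some $k$-gap-planar graphs have $\col_r\geq\Omega(kr^2)$ when $r$ is large? Theorems~\ref{Lower} and~\ref{Col} give $\Omega(kr+r^2)$.
\item Does linear expansion imply $\col_r\leq O(r^2)$? Theorem~\ref{Poly} gives $O(r^3)$, and Theorem~\ref{Col} shows that the exponent cannot be less than 2.
\end{itemize}

\end{document}
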